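\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\sS}{\mathsf S}
\newcommand{\sM}{\mathsf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ran}{Ran}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
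\newtheorem{defi}[theorem]{Definition}

\title[Delocalization of interacting quasiperiodic particles]{On the delocalization of two interacting quasiperiodic particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finite range interaction can destroy Anderson localization of two quasiperiodic particles at arbitrarily large coupling. For particles in opposite analytic potentials with an on-site interaction $U$, the spectrum near the energy $U$ is purely absolutely continuous and carries strong ballistic transport as soon as $|U|$ exceeds the diameter of the one-particle spectrum. Dynamical localization fails for all $U$ outside a countable set. Thus the exclusion of energies in the localization theorem of Bourgain and Kachkovskiy is necessary. We also obtain ballistic pairs of identical almost Mathieu bosons and fermions, including two-magnon states of the quasiperiodic XXZ chain. The results hold at every phase. Absolute continuity and ballistic motion are deduced from exponential dynamical localization for the Aubry dual of the pair.
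\end{abstract}

\maketitle

\section{Introduction and main results}

We study the Hamiltonian of two interacting particles on $\Z$ in quasiperiodic fields:
\begin{equation}\label{H_def}
\begin{aligned}
(H(x)\Psi)(n_1,n_2)={}&\sum_{\pm}\bigl(\Psi(n_1\pm1,n_2)+\Psi(n_1,n_2\pm1)\bigr)\\
&+\bigl(v_1(x+n_1\alpha)+v_2(x+n_2\alpha)+U\one_{\{|n_1-n_2|=r\}}\bigr)\Psi(n_1,n_2).
\end{aligned}
\end{equation}
Here $x\in\T=\R/\Z$, the frequency $\alpha$ is irrational, $v_1,v_2\in C^\omega(\T;\R)$, and $U\in\R$. Two versions of the model will be considered.
\begin{itemize}
\item[(D)] \emph{Distinguishable particles}: $r=0$, and $H(x)$ acts on $\ell^2(\Z^2)$.
\item[(I)] \emph{Identical particles}: $v_1=v_2$, $r\ge1$, and $H(x)$ acts on symmetric or on antisymmetric functions. We identify these spaces with $\ell^2(\{n_1\le n_2\})$ and $\ell^2(\{n_1<n_2\})$. In the symmetric case, the hopping to and from the diagonal then acquires a factor $\sqrt2$.
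\end{itemize}

Let $X_j$ be multiplication by $n_j$, and $X_j(T)=e^{iTH}X_je^{-iTH}$. The mean velocity of the first particle is the bounded operator
\begin{equation}\label{QT_def}
Q_T=\frac{X_1(T)-X_1}{T}=\frac1T\int_0^Te^{itH}\,i[H,X_1]\,e^{-itH}\,dt .
\end{equation}
Following \cite{K,GK}, we say that $H$ has \emph{strong ballistic transport} in an open set $I\subset\R$ if, on $\ran\one_I(H)$, the operators $Q_T$ converge strongly as $T\to+\infty$ and the limit has trivial kernel. We say that $H$ has \emph{metallic pairs} in $I$ if
\begin{itemize}
\item[(a)] $\one_I(H)\ne0$, and the spectrum of $H$ in $I$ is purely absolutely continuous;
\item[(b)] $H$ has strong ballistic transport in $I$;
\item[(c)] $(X_2-X_1)f(H)$ is bounded for every $f\in C_c^\infty(I)$.
\end{itemize}
By (c), the two particles stay together for all times and have the same asymptotic velocity.

Suppose that $v_j(x)=2\lambda\cos2\pi(x+\theta_j)$ with $\lambda>1$, and that $\alpha$ is Diophantine. For $U=0$ and almost every $x$, the operator \eqref{H_def} has a basis of exponentially decaying eigenfunctions \cite{J}. Can the interaction turn this insulator into a conductor? In a random potential, interaction is expected to increase the localization length \cite{Sh}, but strong disorder localizes any fixed number of particles \cite{CS,AW}. For quasiperiodic potentials, Flach, Ivanchenko and Khomeriki \cite{FIK} numerically found extended bound pairs in the localized regime. Frahm and Shepelyansky \cite{FS} observed ballistic pairs, also for interactions of longer range. The main rigorous result points in the other direction. Bourgain and Kachkovskiy \cite{BK} proved localization of two interacting particles at large coupling when the potential has no cosine-type symmetry. For symmetric potentials, such as the cosine itself, their theorem omits neighborhoods of finitely many energies, which are determined by the values of the interaction. It remained open whether delocalization really takes place there. To our knowledge, neither absolutely continuous spectrum nor ballistic motion had been proved for any pair of localized quasiperiodic particles. We show that both occur.

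The mechanism is that a bound pair feels the sum of two potentials, and this sum may be small. The cancellation is known in the physics literature; see \cite{FS} and, for opposite potentials, \cite{ZWYL}. It does not settle the question, since the pair moves through virtual states that feel the full potential, and its effective hopping is therefore quasiperiodic, of infinite range, and energy dependent. Our approach is based on an idea of Kachkovskiy \cite{K}, introduced for one particle in a small potential: exponential dynamical localization of the Aubry dual gives $\ell^1$ bounds in the dual lattice variable, and these make phase-averaged convergence uniform in the phase. We apply duality only along the diagonal of $\Z^2$, so that the relative coordinate becomes an internal degree of freedom. Although $\lambda$ is large, this dual operator turns out to be localized at the energies of the pair. The $\ell^1$ argument is then used three times: for absolute continuity, for the existence of the asymptotic velocity, and for the triviality of its kernel.

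Let $q_n$ be the denominators of the continued fraction approximants of $\alpha$, and put
$$
\beta(\alpha)=\limsup_{n\to\infty}q_n^{-1}\ln q_{n+1}.
$$
All Diophantine numbers satisfy $\beta(\alpha)=0$. Our main result, Theorem \ref{main}, needs some notation and is stated in Section 2. It has the following consequences. The one-particle operator with potential $v$ is denoted by $h=\Delta+v(x+n\alpha)$; its spectrum does not depend on $x$.

\begin{cor}\label{cor_1}
Consider model \textup{(D)} with $v_1=-v_2=v\in C^\omega(\T;\R)$ and $\beta(\alpha)=0$. If $|U|>\diam\sigma(h)$, then there is an open interval $I\ni U$ in which $H(x)$ has metallic pairs for every $x\in\T$.
\end{cor}

For the cosine, this covers $\theta_2=\theta_1+\frac12$ and $|U|>4\lambda+4$, for any $\lambda$. Hence the energy $U$ does have to be excluded in \cite{BK}. For stronger interaction, exact cancellation is not needed, and the whole band of bound pairs is metallic. In the next two statements, $C_0$ is an absolute constant and $I_U=\{E\colon|E-U|<|U|/2\}$.

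\begin{cor}\label{cor_2}
Consider model \textup{(D)} with $v_j(x)=2\lambda\cos2\pi(x+\theta_j)$, $\lambda\ge1$, and $\beta(\alpha)=0$. If
$$
|U|\ge C_0\lambda,\qquad |\cos\pi(\theta_1-\theta_2)|\le(C_0\lambda|U|)^{-1},
$$
then $H(x)$ has metallic pairs in $I_U$ for every $x\in\T$.
\end{cor}

\begin{cor}\label{cor_3}
Consider model \textup{(I)}, for bosons or fermions, with $v_1(x)=v_2(x)=2\lambda\cos2\pi x$, $\lambda\ge1$, and $\beta(\alpha)=0$. If
$$
|U|\ge C_0\lambda,\qquad |\cos\pi r\alpha|\le(C_0\lambda|U|)^{-1},
$$
then $H(x)$ has metallic pairs in $I_U$ for every $x\in\T$.
\end{cor}

For given $\alpha,\lambda,U$, the last inequality holds for a set of $r$ of positive density. Thus two identical almost Mathieu particles can be delocalized by a finite range interaction at every coupling and every Diophantine frequency. Since $C_0$ does not depend on $\alpha$, one can also fix $r=1$ and take almost any $\alpha$ in an interval around $\frac12$. The fermionic operator is then the two-magnon sector of the XXZ chain
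$$
\sum_n\bigl(\sigma_n^+\sigma_{n+1}^-+\sigma_n^-\sigma_{n+1}^++U\mathcal N_n\mathcal N_{n+1}+2\lambda\cos2\pi(x+n\alpha)\,\mathcal N_n\bigr),\qquad\mathcal N_n=\sigma_n^+\sigma_n^- .
$$
This chain therefore has ballistic droplets for suitable $U$ and $\alpha$ at any field strength, in contrast with droplet localization in a random field \cite{BW,EKS}.

Our last result concerns weak interactions and does not use quasiperiodicity. It rests on an exact bounded solution at the energy $U$, which is the two-particle form of Yang's $\eta$-pairing state \cite{Y}.

\begin{theorem}\label{weak}
Let $V\colon\Z\to\R$ be bounded, and let $H$ be the operator of model \textup{(D)} with the external potential replaced by $V(n_1)-V(n_2)$. For $p>1$, put
$$
\mathcal M_p(T)=\frac1T\int_0^\infty e^{-t/T}\sum_{n\in\Z}|n|^p\,\bigl|(e^{-itH}\delta_{(0,0)})(n,n)\bigr|^2\,dt .
$$
Then $\mathcal M_p(T)\to\infty$ for all $U$ outside a countable set. For Lebesgue almost every $U$, there is $c>0$ such that
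$$
\mathcal M_p(T)\ge c\,\bigl(T^{1/2}/\ln^2T\bigr)^{p-1}\quad\text{for all large }T.
$$
\end{theorem}

Two questions are not answered here. Theorem \ref{weak} does not determine the spectral type for $|U|\le\diam\sigma(h)$. We also do not treat identical particles with an on-site interaction, which is the particular case simulated in \cite{FIK}.

\section{Preliminaries and the main result}

\subsection{Covariant operators and duality}
Let $\cK=\ell^2(\mathcal R)$ with $\mathcal R\subset\Z$. Inner products are linear in the second argument. For $0<\rho\le1$, let $\cA_\rho$ be the set of series
$$
a=\sum_{k,l\in\Z}a_{kl}\,\sM^l\sS^k,\qquad\|a\|_\rho=\sum_{k,l}\|a_{kl}\|\,e^{\rho(|k|+|l|)}<\infty .
$$
The coefficients are bounded operators from $\CC$ or $\cK$ to $\CC$ or $\cK$; when both spaces are $\CC$, we call $a$ \emph{scalar}. The symbols $\sS,\sM$ are unitary, commute with the coefficients, and satisfy $\sS\sM=e^{2\pi i\alpha}\sM\sS$. The norm is submultiplicative, and $\|a^*\|_\rho=\|a\|_\rho$. We write $\Delta=\sS+\sS^{-1}$, and identify a function $v$ on $\T$ with $\sum_l\hat v(l)\sM^l$.

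Each $a$ defines a family of operators $a(x)$ and a dual family $\wt a(\theta)$ on vector-valued sequences, by the rules
\begin{align*}
a(x)\colon&\quad(\sS u)(n)=u(n+1),&&(\sM u)(n)=e^{2\pi i(x+n\alpha)}u(n);\\
\wt a(\theta)\colon&\quad(\sS\psi)(m)=e^{2\pi i(\theta+m\alpha)}\psi(m),&&(\sM\psi)(m)=\psi(m-1).
\end{align*}
Their norms on $\ell^1$, $\ell^2$ and $\ell^\infty$ are at most $\|a\|_\rho$, and the family $a(x)$ determines $a$. Both families are covariant: a translation by one site amounts to a shift of the phase by $\alpha$. The matrix elements
\begin{equation}\label{entries}
\wt a(\theta)(m+l,m)=\sum_ka_{kl}e^{2\pi ik(\theta+m\alpha)}
\end{equation}
are holomorphic for $|\im\theta|<\rho/2\pi$. A scalar $a$ is called \emph{real} if the matrices $a(x)$ are real, that is, $a_{k,-l}=\overline{a_{kl}}$. For real self-adjoint $a$, \eqref{entries} gives
\begin{equation}\label{even}
\wt a(-\theta)(-m',-m)=\wt a(\theta)(m,m').
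\end{equation}
Define the derivation $D\colon\cA_\rho\to\cA_{\rho/2}$ by $(Da)_{kl}=ika_{kl}$. If $X$ denotes multiplication by $n$, then
$$
(Da)(x)=i[a(x),X],\qquad\wt{Da}(\theta)=(2\pi)^{-1}\partial_\theta\wt a(\theta).
$$

To put \eqref{H_def} in this form, take $n=n_1$, and let $\mathcal R$ be the range of the relative coordinate $n_2-n_1$. Then $X=X_1$ and
\begin{equation}\label{split}
H=H_0+UP,\qquad P=\iota\iota^*,\qquad\|H_0\|_\rho\le\mu:=11+\|v_1\|_\rho+\|v_2\|_\rho .
\end{equation}
Here $\iota\colon\CC\to\cK$ maps $1$ to the basis vector with $n_2-n_1=r$, and $11$ bounds the norm of the hopping terms. We write $\Pi=1-P$.

Aubry duality is the unitary map $\Psi\mapsto\wt\Psi$ of $L^2(\T;\ell^2(\Z;\cK))$ defined by
\begin{equation}\label{duality}
\Psi(x,n)=\sum_{m\in\Z}e^{2\pi imx}\int_\T e^{2\pi in(\theta+m\alpha)}\wt\Psi(\theta,m)\,d\theta .
\end{equation}
It transforms $\int^\oplus a(x)\,dx$ into $\int^\oplus\wt a(\theta)\,d\theta$, as one checks on $\sS$ and $\sM$. It also fixes the constant functions $\delta_0\otimes\xi$, $\xi\in\cK$. Let $\chi_m$ be the projection of $\ell^2(\Z;\cK)$ onto the site $m$. We use the key estimate of \cite{K} in the following form.

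\begin{prop}\label{prop_l1}
If $\Psi\colon\T\to\ell^2(\Z;\cK)$ is continuous, then
$$
\max_{x\in\T}\|\Psi(x)\|\le\sum_{m\in\Z}\Bigl(\int_\T\|\chi_m\wt\Psi(\theta)\|^2\,d\theta\Bigr)^{1/2}.
$$
\end{prop}

\begin{proof}
By \eqref{duality} and Parseval's identity, the $m$th term on the right is the norm of the $m$th Fourier coefficient of $\Psi$.
\end{proof}

\subsection{Main results}
Our hypothesis says that the eigenvalue equation is equivalent to a small perturbation of the free scalar equation. The perturbation may depend on the energy in an arbitrary way.

\begin{defi}\label{def_channel}
Let $H=H^*\in\cA_\rho$ have coefficients acting in $\cK$, and let $I\subset\R$ be open. We say that $H$ has an \emph{$\varepsilon$-free channel} on $I$ if, for every $E\in I$, there are
\begin{itemize}
\item a scalar $F=\Delta-s+W$, with $s\in[-2,2]$, $W$ real and self-adjoint, and $\|W\|_\rho\le\varepsilon$;
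\item elements $Y,Z,R\in\cA_\rho$, with coefficients acting as $\cK\to\CC$, $\CC\to\cK$, $\cK\to\cK$ respectively, and a real number $\gamma\ne0$,
\end{itemize}
such that
\begin{equation}\label{channel}
(H-E)Z=\gamma Y^*F,\qquad ZY+R(H-E)=1,
\end{equation}
and if $\|Y\|_\rho$, $\|Z\|_\rho$, $\|R\|_\rho$, $|\gamma|^{-1}$ are bounded on compact subsets of $I$.
\end{defi}

Taking adjoints in the first identity, we obtain
\begin{equation}\label{channel_adj}
\gamma FY=Z^*(H-E).
\end{equation}

\begin{theorem}\label{main}
For every $\rho\in(0,1]$, there is $\varepsilon_0(\rho)>0$ with the following property. If $\beta(\alpha)=0$ and $H\in\cA_\rho$ has an $\varepsilon_0(\rho)$-free channel on $I$, then, for every $x\in\T$, the operator $H(x)$ has purely absolutely continuous spectrum and strong ballistic transport in $I$.
\end{theorem}

We can verify the hypothesis in two situations. In the first, we conjugate $H$ by $(-1)^{n_2}$, which has no effect on properties (a)--(c).

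\begin{prop}\label{prop_edge}
In model \textup{(D)}, let $v_1=-v_2=v$ and $|U|>\diam\sigma(h)$. Then there is $\rho>0$ such that, for every $\varepsilon>0$, the conjugated operator has an $\varepsilon$-free channel on $I\setminus\{U\}$ for some open interval $I\ni U$. For every $x$, the point $U$ belongs to the spectrum of $H(x)$ and is not an eigenvalue.
\end{prop}

\begin{prop}\label{prop_band}
For every $\varepsilon>0$, there is $C\ge4$ such that the following holds in models \textup{(D)} and \textup{(I)}. If
$$
|U|\ge C\mu,\qquad\|v_1+v_2(\cdot+r\alpha)\|_\rho\le(C|U|)^{-1},
$$
then $H$ has an $\varepsilon$-free channel on an open subset of $I_U$ that contains $\sigma(H(x))\cap I_U$ for all $x$.
\end{prop}

\section{Proof of Theorem \ref{main}}

Put $\delta=\rho/1000$. We take $\varepsilon_0\le\delta^3/2$, and will decrease it once more in Lemma \ref{lemma_flux}. An operator $F$ as in Definition \ref{def_channel}, with $\varepsilon=\varepsilon_0$, will be called \emph{admissible}. We write $\|t\|_\T=\dist(t,\Z)$.

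\subsection{The scalar equation}
The first lemma is standard; we include a proof.

\begin{lemma}\label{lemma_sine}
Uniformly in $t\in\R$ and in nonempty sets $\mathcal J$ of at most $n$ consecutive integers,
$$
\ln\min_{j\in\mathcal J}\|t+j\alpha\|_\T-o(n)\le\sum_{j\in\mathcal J}\ln|2\sin\pi(t+j\alpha)|\le o(n).
$$
\end{lemma}

\begin{proof}
It suffices to consider $\#\mathcal J=n$. The function $g(t)=\ln|2\sin\pi t|$ has zero mean. For $0<\eta<\frac12$, the function $g_\eta(t)=g(\max\{\|t\|_\T,\eta\})$ is continuous, and $0\le g_\eta(t)-g(t)\le\ln_+(\eta/\|t\|_\T)$. By unique ergodicity, $\sum_jg_\eta(t+j\alpha)=n\int g_\eta+o(n)$. Since $\int g_\eta\to0$ as $\eta\to0$, the upper bound follows.

Let $q\le n<q'$ be consecutive denominators of $\alpha$. Divide $\mathcal J$ into at most $2n/q$ blocks of length at most $q$. The points $t+j\alpha$ from one block are $1/(2q)$-separated. After removing the one closest to $0$, they contribute at most $\sum_{i\ge1}\ln_+(4q\eta/i)\le4q\eta$ to the sum of $g_\eta-g$. All $n$ points are $1/(2q')$-separated, so all removed points but one are at distance at least $1/(4q')$ from $0$. Therefore
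$$
\sum_{j\in\mathcal J}(g_\eta-g)(t+j\alpha)\le8\eta n+2n\frac{\ln4q'}{q}-\ln\min_{j\in\mathcal J}\|t+j\alpha\|_\T .
$$
The middle term is $o(n)$ because $\beta(\alpha)=0$, and $\eta$ is arbitrary.
\end{proof}

For $k\in\Z$, put $b=\lfloor|k|/4\rfloor$ and
$$
\Theta_k=\{\theta\in\T\colon\|2\theta+l\alpha\|_\T<e^{-\delta|k|}\text{ for some }|l|\le3|k|\}.
$$
This set has measure at most $2(6|k|+1)e^{-\delta|k|}$, and does not depend on $F$. A subscript $\Lambda$ will denote the restriction of a matrix to $\Lambda\subset\Z$.

The next lemma follows the interpolation argument of \cite{J}, which was extended to long-range hopping in \cite{BJ,AJ}. Our hopping depends on $\theta$, so the determinants are not trigonometric polynomials. We count their zeros instead, in the spirit of \cite{HS}.

\begin{lemma}\label{lemma_green}
Let $|k|\ge k_0(\alpha,\rho)$, $\theta\in\T\setminus\Theta_k$, and let $F$ be admissible. Then there are $a\in\{0,k\}$ and an interval $\Lambda\supset[a-b,a+b]$ of $4b+1$ sites such that
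\begin{equation}\label{green}
|\wt F_\Lambda(\theta)^{-1}(m,m')|\le e^{9\delta|k|-\rho|m-m'|},\qquad m,m'\in\Lambda .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda_0=[-2b,2b]$, $N=4b+1$, and $d(t)=\det\wt F_{\Lambda_0}(t)$. First consider complex $t$ with $|\im t|=\delta/2\pi$. Writing $z=e^{2\pi it}$ and $s=\zeta+\bar\zeta$ with $|\zeta|=1$, we have
$$
2\cos2\pi t-s=z^{-1}(z-\zeta)(z-\bar\zeta).
$$
The modulus of this function is at least $2\cosh\delta-2\ge\delta^2$, and the logarithm of the modulus has mean $\delta$ on each of the two lines. Let $\mathcal D$ be the diagonal matrix with entries $2\cos2\pi(t+m\alpha)-s$, $m\in\Lambda_0$. By unique ergodicity, $\ln|\det\mathcal D|=\delta N+o(N)$, uniformly in $s$ and $t$.

We have $\wt F_{\Lambda_0}=\mathcal D(1+\mathcal D^{-1}\wt W_{\Lambda_0})$. By \eqref{entries}, the matrix $\mathcal D^{-1}\wt W_{\Lambda_0}$ is bounded by $\delta/2$ in the submultiplicative norm $\sum_le^{\rho|l|}\max_m|B(m+l,m)|$. Hence, on both lines and for large $N$,
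\begin{equation}\label{lines}
e^{-\delta N}\le|d(t)|\le e^{3\delta N},\qquad|\wt F_{\Lambda_0}(t)^{-1}(m,m')|\le2\delta^{-2}e^{-\rho|m-m'|}.
\end{equation}
The cofactors of $\wt F_{\Lambda_0}(t)$ are holomorphic and periodic. By \eqref{lines} and the maximum principle, the $(m,m')$ cofactor is bounded for real $t$ by
\begin{equation}\label{cofactor}
2\delta^{-2}e^{3\delta N-\rho|m-m'|}.
\end{equation}

By \eqref{even}, $d$ is even. Thus $d(t)=g(2\cos2\pi t)$, with $g$ holomorphic near the filled ellipse $\mathcal E=\{2\cos2\pi t\colon|\im t|\le\delta/2\pi\}$. If $W=0$, then $g$ is a polynomial of degree $N$ with all zeros in $[-2,2]$. The bounds \eqref{lines} also hold for $\tau W$, $0\le\tau\le1$, so the argument principle shows that $g$ always has exactly $N$ zeros in $\mathcal E$. Let $p$ be a polynomial of degree $N$ with these zeros, normalized by $\max_{[-2,2]}|p|=1$. Bernstein's lemma gives $|p|\le e^{\delta N}$ on $\partial\mathcal E$. Applying the maximum principle to $p/g$, we get
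\begin{equation}\label{g_lower}
|g(w)|\ge e^{-2\delta N}|p(w)|,\qquad w\in[-2,2].
\end{equation}

Now interpolate $p$ at the $N+1$ points $w_j=2\cos2\pi(\theta+j\alpha)$, where $j\in[-b,b]\cup[k-b,k+b]$. For $w=2\cos2\pi t\in[-2,2]$, the Lagrange polynomials satisfy
$$
\prod_{i\ne j}\frac{|w-w_i|}{|w_j-w_i|}=\prod_{i\ne j}\frac{|2\sin\pi(\theta-t+i\alpha)|\,|2\sin\pi(\theta+t+i\alpha)|}{|2\sin\pi(i-j)\alpha|\,|2\sin\pi(2\theta+(i+j)\alpha)|}\le e^{3\delta|k|+o(|k|)}.
$$
Indeed, $i$ ranges over at most three runs of consecutive integers, and Lemma \ref{lemma_sine} applies to each. In the denominator, we use $\|(i-j)\alpha\|_\T\ge e^{-o(|k|)}$, which follows from $\beta(\alpha)=0$, and $\theta\notin\Theta_k$. Consequently, $|p(w_j)|\ge e^{-3\delta|k|-o(|k|)}$ for some $j$, and \eqref{g_lower} gives $|d(\theta+j\alpha)|\ge e^{-5\delta|k|-o(|k|)}$. Take $\Lambda=j+\Lambda_0$. Covariance, Cramer's rule and \eqref{cofactor} yield \eqref{green}.
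\end{proof}

For Schr\"odinger operators, the velocity of a Bloch wave is a nonzero Wronskian; compare \cite{AJM,K}. We need a version of this fact for infinite range. See \cite{LWYZ} for a general study of the center dynamics of long-range operators.

\begin{lemma}\label{lemma_flux}
Let $\varepsilon_0(\rho)$ be small enough, $F$ admissible, and $2\theta\notin\alpha\Z+\Z$. If $\varphi\in\ell^1(\Z)$ is nonzero and $\wt F(\theta)\varphi=0$, then $\la\varphi,\wt{DF}(\theta)\varphi\ra\ne0$.
\end{lemma}

\begin{proof}
Denote the entries of the real symmetric matrix $F(0)$ by $F_{ij}$. The bounded sequence $u(n)=\sum_m\varphi(m)e^{2\pi in(\theta+m\alpha)}$ solves $F(0)u=0$. Its flux
$$
\Phi=\sum_{i\le n<j}F_{ij}\im\bigl(\overline{u(i)}u(j)\bigr)
$$
does not depend on $n$, since its increment equals $\im\bigl(\overline{u(n)}(F(0)u)(n)\bigr)=0$. Let $\mathbb M$ denote the mean over $n\in\Z$. By Parseval's identity for almost periodic sequences,
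$$
\la\varphi,\wt{DF}(\theta)\varphi\ra=\mathbb M\sum_kikF_{n,n+k}\overline{u(n)}u(n+k)=-2\,\mathbb M\sum_{k>0}kF_{n,n+k}\im\bigl(\overline{u(n)}u(n+k)\bigr)=-2\Phi .
$$
The sequences $u$ and $\bar u$ have disjoint sets of frequencies. Therefore $\re u$ and $\im u$ span a two-dimensional real space $\mathcal V$ of bounded solutions, and $\Phi=\Omega(\re u,\im u)$, where
$$
\Omega(y,y')=\sum_{i\le0<j}F_{ij}\bigl(y(i)y'(j)-y(j)y'(i)\bigr).
$$
It remains to show that the alternating form $\Omega$ does not vanish identically on $\mathcal V$.

Put $|y|_*=\sup_ne^{-\rho|n|/2}|y(n)|$. The operator $W(0)$ has norm at most $\varepsilon_0$ with respect to $|\cdot|_*$. Since $|s|\le2$, the solution of the free equation with initial values $0,1$ is bounded by $|n|$. Variation of constants in $(\Delta-s)y=-W(0)y$ gives
$$
|y|_*\le C(\rho)\bigl(|y(0)|+|y(1)|+\varepsilon_0|y|_*\bigr),\qquad y\in\mathcal V .
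$$
If $C(\rho)\varepsilon_0\le\frac12$, the last term can be absorbed, and $y\mapsto(y(0),y(1))$ is a bijection of $\mathcal V$ onto $\R^2$. Let $y,y'$ correspond to $(1,0)$ and $(0,1)$. Then $|y|_*,|y'|_*\le2C(\rho)$, and
$$
|\Omega(y,y')-1|\le8C(\rho)^2\varepsilon_0\max_{k\ge1}ke^{-\rho k/2}<1
$$
for small $\varepsilon_0(\rho)$.
\end{proof}

\subsection{Localization for the dual operator}
Fix a compact interval $J\subset I$. From now on, the constants $C,c>0$ may depend on $H$, $J$, $\alpha$ and $\rho$. For $B=e^{-it\wt H(\theta)}\one_J(\wt H(\theta))$, the next lemma gives exponential dynamical localization in expectation; compare \cite{GJ,JK}.

\begin{lemma}\label{lemma_edl}
There are measurable functions $\omega_k\colon\T\to[0,1]$ with $\|\omega_k\|_{L^4}\le Ce^{-c|k|}$ such that
\begin{equation}\label{edl}
\|\chi_{m+k}B\chi_m\|\le\omega_k(\theta+m\alpha)\|B\|,\qquad m,k\in\Z,\quad\theta\in\T,
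\end{equation}
for every bounded operator $B$ that commutes with $\wt H(\theta)$ and satisfies $B=B\one_J(\wt H(\theta))$.
\end{lemma}

\begin{proof}
By covariance, we may take $m=0$. Put $\omega_k(\theta)=1$ if $|k|<k_0$ or $\theta\in\Theta_k$. Otherwise, divide $J$ into at most $C/\eta$ disjoint intervals $J_i$ of length at most $\eta=e^{-\rho|k|/8}$. Fix $i$, choose $E\in J_i$, and apply Lemma \ref{lemma_green} to the corresponding $F$. This gives $a=a_i\in\{0,k\}$ and an interval $\Lambda$.

Let $\psi$ be a unit vector in $\ran\one_{J_i}(\wt H)$, and $\varphi=\wt Y\psi$. Then $\|\varphi\|\le C$, and $\|\wt F\varphi\|\le C\eta$ by \eqref{channel_adj}. For $n\in\Lambda$,
$$
\varphi(n)=\sum_{n'\in\Lambda}\wt F_\Lambda^{-1}(n,n')\Bigl((\wt F\varphi)(n')-\sum_{n''\notin\Lambda}\wt W(n',n'')\varphi(n'')\Bigr).
$$
If $|n-a|\le b/2$, then $|n-n''|\ge b/2$ in the last sum, and \eqref{green} implies
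$$
|\varphi(n)|\le C|k|e^{9\delta|k|}\bigl(\eta+e^{-\rho b/2}\bigr)\le Ce^{10\delta|k|}\eta .
$$
By \eqref{channel}, $\psi=\wt Z\varphi+\wt R(\wt H-E)\psi$. The sites with $|n-a|>b/2$ contribute at most $Ce^{-\rho b/2}$ to $(\wt Z\varphi)(a)$. We conclude that $\|\chi_a\one_{J_i}(\wt H)\|\le Ce^{10\delta|k|}\eta$.

For $a\in\{0,k\}$, let $J^a$ be the union of the intervals $J_i$ with $a_i=a$. Then
$$
\|\chi_a\one_{J^a}(\wt H)\|^2\le\sum_{i\colon a_i=a}\|\chi_a\one_{J_i}(\wt H)\|^2\le Ce^{20\delta|k|}\eta\le Ce^{-\rho|k|/10}.
$$
Since
$$
\chi_kB\chi_0=\chi_kB\one_{J^0}(\wt H)\chi_0+\chi_k\one_{J^k}(\wt H)B\chi_0,
$$
we can take $\omega_k(\theta)=\min\{1,Ce^{-\rho|k|/20}\}$. The $L^4$ bound follows from the estimate on the measure of $\Theta_k$.
\end{proof}

\begin{cor}\label{cor_dual}
\textup{(i)} For almost every $\theta$, the spectrum of $\wt H(\theta)$ in $J$ is pure point, and $\la\psi,\wt{DH}(\theta)\psi\ra\ne0$ for every eigenvector $\psi$ with eigenvalue in $J$.

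\textup{(ii)} If $\mathcal N\subset J$ is a Borel set of Lebesgue measure zero, then $\one_{\mathcal N}(\wt H(\theta))=0$ for almost every $\theta$.
\end{cor}

\begin{proof}
We first check that $\chi_m\one_J(\wt H)$ is compact, although $\cK$ may be infinite-dimensional. Let $J'\subset J$ be an interval and $E\in J'$, with $|J'|\,\|R\|_\rho<1$. Iterating the second identity in \eqref{channel}, we get the norm convergent series
$$
\one_{J'}(\wt H)=\sum_{n\ge0}\wt R^n\wt Z\wt Y(\wt H-E)^n\one_{J'}(\wt H).
$$
The operators $\chi_m\wt R^n\wt Z$ act on scalar sequences and have summable matrix elements, so they are compact. It remains to divide $J$ into finitely many such intervals $J'$.

For almost every $\theta$, we have $2\theta\notin\alpha\Z+\Z$ and $\sum_k\omega_k(\theta+m\alpha)<\infty$ for all $m$. Fix such a $\theta$. By \eqref{edl} and the compactness just proved, the orbits $\{e^{-it\wt H}\one_J(\wt H)(\delta_m\otimes\xi)\}_{t\in\R}$ are precompact. Hence the spectrum in $J$ is pure point.

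Let $\psi$ be an eigenvector with eigenvalue $E\in J$. Taking for $B$ in \eqref{edl} the projection onto $\psi$, we see that $\psi\in\ell^1(\Z;\cK)$. By \eqref{channel} and \eqref{channel_adj}, the sequence $\varphi=\wt Y\psi\in\ell^1(\Z)$ satisfies $\wt Z\varphi=\psi$ and $\wt F\varphi=0$. Apply $D$ to the first identity in \eqref{channel}:
$$
(DH)Z+(H-E)DZ=\gamma(DY^*)F+\gamma Y^*DF .
$$
Evaluating this between $\psi$ and $\varphi$ gives $\la\psi,\wt{DH}\psi\ra=\gamma\la\varphi,\wt{DF}\varphi\ra$, which is nonzero by Lemma \ref{lemma_flux}. This proves (i).

For (ii), let $\mathcal G$ be the set of triples $(\theta,E,\psi)$ with $\|\psi\|=1$, $\wt H(\theta)\psi=E\psi$, and $\la\psi,\wt{DH}(\theta)\psi\ra\ne0$. It is a separable metric space. For two triples tending to $(\theta_0,E_0,\psi_0)\in\mathcal G$,
$$
(E'-E)\la\psi,\psi'\ra=\la\psi,(\wt H(\theta')-\wt H(\theta))\psi'\ra=2\pi(\theta'-\theta)\bigl(\la\psi_0,\wt{DH}(\theta_0)\psi_0\ra+o(1)\bigr).
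$$
Thus $\mathcal G$ is a countable union of sets on each of which $\theta$ is a Lipschitz function of $E$. The phases of the triples with $E\in\mathcal N$ therefore form a set of measure zero. Together with (i), this proves (ii).
\end{proof}

\subsection{From the dual operator to every phase}
\begin{proof}[Proof of Theorem \ref{main}]
Let $\Psi_0=\delta_0\otimes\xi$, where $\xi\in\cK$ is a unit vector. By covariance, what we prove for all such vectors and all $x$ also holds for the vectors $\delta_n\otimes\xi$, whose span is dense.

\emph{Absolute continuity.} Let $\mathcal N$ be a compact set of measure zero in the interior of $J$. Choose continuous functions $0\le f_j\le1$ that are supported in $J$ and decrease to $\one_{\mathcal N}$. By Proposition \ref{prop_l1}, for every $x$,
\begin{equation}\label{ac}
\|\one_{\mathcal N}(H(x))\Psi_0\|\le\|f_j(H(x))\Psi_0\|\le\sum_m\|\chi_mf_j(\wt H(\cdot))\Psi_0\|_{L^2}.
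\end{equation}
The $m$th term is at most $\|\omega_m\|_{L^2}$ by \eqref{edl}, and tends to zero as $j\to\infty$ by Corollary \ref{cor_dual}(ii). So the left hand side vanishes. By inner regularity of spectral measures, and since $J$ is arbitrary, the spectrum of $H(x)$ in $I$ is purely absolutely continuous.

\emph{Existence of the limit.} Let $f,g$ be smooth real functions supported in $J$, with $gf=f$. From \eqref{QT_def}, $\|[e^{itH(x)},Q_T(x)]\|\le C|t|/T$. Hence, uniformly in $x$,
\begin{equation}\label{commute}
\|[f(H),Q_T]\|=O(1/T),\qquad\|Q_Tf(H)-g(H)Q_Tf(H)\|=O(1/T).
\end{equation}
Let $\wt Q_T(\theta)$ be the dual of $Q_T(x)$. If $\wt H\psi=E\psi$, then $\wt Q_T\psi\to\one_{\{E\}}(\wt H)\wt{DH}\psi$ by the mean ergodic theorem. By Corollary \ref{cor_dual}(i), for almost every $\theta$ the operators $\wt Q_T$ converge strongly on $\ran\one_J(\wt H)$ to the diagonal part of the velocity,
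$$
\wt Q=\sum_{E\in J}\one_{\{E\}}(\wt H)\,\wt{DH}\,\one_{\{E\}}(\wt H),
$$
and $\wt Q$ is injective on this subspace. Next, apply \eqref{edl} to $g(\wt H)e^{it\wt H}$ and $e^{-it\wt H}f(\wt H)$. Together with H\"older's inequality, this gives, uniformly in $T$,
$$
\|\chi_mg(\wt H)\wt Q_Tf(\wt H)\Psi_0\|_{L^2}\le C\sum_{l,l'}\|\omega_{m-l}\|_{L^4}\,e^{-\rho|l-l'|/2}\,\|\omega_{l'}\|_{L^4}\le Ce^{-c|m|}.
$$
By dominated convergence,
$$
\sum_m\bigl\|\chi_m\bigl(g(\wt H)\wt Q_T-\wt Q\bigr)f(\wt H)\Psi_0\bigr\|_{L^2}\to0 .
$$
Proposition \ref{prop_l1} and \eqref{commute} now show that $Q_T(x)f(H(x))\Psi_0$ is Cauchy as $T\to+\infty$, uniformly in $x$. Therefore $Q_T(x)f(H(x))$ has a strong limit $Q^f(x)$ for every $x$. This limit is strongly continuous in $x$, and its dual is $\wt Qf(\wt H)$. By \eqref{commute}, it is self-adjoint and commutes with $f(H(x))$. As $f$ and $J$ vary, the ranges of $f(H(x))$ span a dense subspace of $\ran\one_I(H(x))$. Hence $Q_T(x)$ converges strongly on $\ran\one_I(H(x))$ to an operator $Q(x)$.

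\emph{The kernel.} Let $\phi_j(t)=\max\{0,1-j|t|\}$. The function $x\mapsto\phi_j(Q^f(x))f(H(x))\Psi_0$ is continuous, and its dual is $B_j(\theta)\Psi_0$, where
$$
B_j=\phi_j\bigl(\wt Qf(\wt H)\bigr)f(\wt H).
$$
The operators $B_j$ are uniformly bounded and satisfy the assumptions of Lemma \ref{lemma_edl}. Since $\wt Q$ is injective on $\ran\one_J(\wt H)$, they tend to zero strongly for almost every $\theta$. Arguing as in \eqref{ac}, we obtain
$$
f(H(x))\one_{\{0\}}(Q^f(x))=0\quad\text{for every }x .
$$
Suppose that $\Psi\in\ran\one_I(H(x))$ and $Q(x)\Psi=0$. Then $Q^f(x)\Psi=0$ by \eqref{commute}, and so $f(H(x))\Psi=0$. This holds for all $f$ and $J$, whence $\Psi=0$.
\end{proof}

\section{Proofs of the propositions and corollaries}

\begin{lemma}\label{lemma_inverse}
If $a\in\cA_\rho$ and $a(x)$ is invertible for all $x\in\T$, then $a$ is invertible in $\cA_{\rho'}$ for some $\rho'>0$.
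\end{lemma}

\begin{proof}
Conjugation by $e^{2\pi iyX}$ multiplies $a_{kl}$ by $e^{2\pi iky}$. Thus $e^{-2\pi iyX}a(x)e^{2\pi iyX}$ extends holomorphically in $(x,y)$ to a complex neighborhood of $\T^2$, and has a uniformly bounded inverse in a smaller one. The $(0,k)$ entry of the inverse equals $e^{2\pi iky}a(x)^{-1}(0,k)$. By the Cauchy estimates, the $l$th Fourier coefficient of $a(x)^{-1}(0,k)$ decays exponentially in $|k|+|l|$. By covariance, these coefficients define the required inverse.
\end{proof}

Consider model (D) with opposite potentials. After conjugation by $(-1)^{n_2}$, the operator $H_0$ becomes $L=h\otimes1-1\otimes h$. If $\Psi$ is regarded as a matrix, then $L\Psi=[h,\Psi]$, and $\iota f$ is the diagonal matrix with entries $f(n)$. Put $\nabla=\sS-1$, and define $\Gamma$ by
$$
(\Gamma u)(n,n+1)=u(n),\qquad(\Gamma u)(n+1,n)=-u(n),
$$
all other entries being zero. The potential commutes with diagonal matrices, so
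\begin{equation}\label{ward}
L\iota=\Gamma\nabla,\qquad\iota^*\Gamma=0,\qquad\Gamma^*\Gamma=2 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop_edge}]
We have $\|L(x)\|=\diam\sigma(h)$. For real $E$ near $U$, put
$$
G=(E-L)^{-1},\qquad A=\Gamma^*G\Gamma,\qquad\kappa=E(E-U)/U .
$$
The operator $G(x)$ is strictly positive or strictly negative. By \eqref{ward}, the same is true of the real symmetric matrix $A(x)$. By Lemma \ref{lemma_inverse} at $E=U$, followed by a Neumann series, there is $\rho>0$ such that $G$, $A$ and $A^{-1}$ are bounded in $\cA_\rho$ for $E$ near $U$.

From \eqref{ward}, $G\iota=E^{-1}(\iota+G\Gamma\nabla)$. Using this identity and its adjoint, we get $\iota^*G\iota=E^{-1}+E^{-2}\nabla^*A\nabla$. Since $H-E=UP-G^{-1}$, it follows that
\begin{equation}\label{divergence}
(H-E)G\iota=\iota(U\iota^*G\iota-1)=UE^{-2}\,\iota\,(\nabla^*A\nabla-\kappa).
\end{equation}
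The coefficient $A$ need not be close to a constant. However, if $\nabla^*A\nabla f=\kappa f$, then the current $A\nabla f$ satisfies an almost free equation. Accordingly, for $E\ne U$ we set
\begin{gather*}
F=-\nabla\nabla^*+\kappa A^{-1}=\Delta-2+\kappa A^{-1},\qquad Y=A\nabla\iota^*,\qquad Z=\frac U\kappa\,G\iota\nabla^*,\\
R=-G-\frac{E^2}{\kappa}\,GPG,\qquad\gamma=-\frac{U^2}{\kappa E^2}.
\end{gather*}
The first identity in \eqref{channel} follows from \eqref{divergence} and $(\nabla^*A\nabla-\kappa)\nabla^*=-\nabla^*AF$. For the second, use $UGP=1+G(H-E)$ and the adjoint of \eqref{divergence}:
$$
ZY=UGP+\frac U\kappa\,G\iota(\nabla^*A\nabla-\kappa)\iota^*=1+\Bigl(G+\frac{E^2}{\kappa}GPG\Bigr)(H-E).
$$
Finally, $\|\kappa A^{-1}\|_\rho\le\varepsilon$ on a small interval $I\ni U$, and the remaining bounds of Definition \ref{def_channel} hold on compact subsets of $I\setminus\{U\}$.

By \eqref{ward}, $(H-U)\iota f=\Gamma\nabla f$. Indicator functions of long intervals therefore give a Weyl sequence, and $U\in\sigma(H(x))$. Suppose that $H(x)\Psi=U\Psi$ with $\Psi\in\ell^2$, and let $f=\iota^*\Psi$. The adjoint of \eqref{divergence} at $E=U$ gives $\nabla^*A\nabla f=0$. Since $A$ is definite, $\nabla f=0$, and so $f=0$. Then $\Psi=UG\iota f=0$.
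\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_band}]
We use the Schur complement. For $E\in I_U$, we have $|E|>2\mu$. Put
$$
R=-\sum_{n\ge0}E^{-n-1}\Pi(H_0\Pi)^n,\qquad Y=\iota^*,\qquad Z=\iota-RH_0\iota .
$$
Thus $R$ is the inverse of $\Pi(H-E)\Pi$ on $\ran\Pi$, and $\|R+E^{-1}\Pi\|_\rho\le2\mu E^{-2}$. Direct multiplication gives $ZY+R(H-E)=1$ and $(H-E)Z=\iota F_0$, where
$$
F_0=U-E+\iota^*H_0\iota-\iota^*H_0RH_0\iota .
$$
Here $\iota^*H_0\iota=v_1+v_2(\cdot+r\alpha)$. The operator $\Pi H_0\iota$ contains only the hopping to the lines $n_2-n_1=r\pm1$, so its norm is at most $11$. On each of these lines, it produces the sum of two neighboring values of the given sequence. Therefore
$$
\iota^*H_0\Pi H_0\iota=\nu(2+\Delta),
$$
where $\nu=1$ for fermions with $r=1$, $\nu=3$ for bosons with $r=1$, and $\nu=2$ otherwise. With $\gamma=\nu/E$, we obtain $F_0=\gamma(\Delta-s(E)+W)$, where $W$ is real and self-adjoint,
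$$
s(E)=\frac{E(E-U)}\nu-2,\qquad\|W\|_\rho\le\frac{|E|}{C|U|}+\frac{242\mu}{|E|}\le\frac{486}{C}.
$$
Choose $C$ so that $\|W\|_\rho\le\varepsilon/4$, and let $I=\{E\in I_U\colon|s(E)|<2+\varepsilon/2\}$. For $E\in I$, replace $s(E)$ by the nearest point of $[-2,2]$ and absorb the difference into $W$. This gives an $\varepsilon$-free channel on $I$. For $E\in I_U\setminus I$, the Schur complement $F_0(x)$ is invertible, and hence $E\notin\sigma(H(x))$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor_1}--\ref{cor_3}]
For Corollary \ref{cor_1}, use Proposition \ref{prop_edge} with $\varepsilon=\varepsilon_0(\rho)$, and shrink $I$ so that it does not meet $\sigma(H_0)$. Since $U$ is in the spectrum and is not an eigenvalue, $\one_{I\setminus\{U\}}(H(x))=\one_I(H(x))\ne0$. Theorem \ref{main} gives (a) and (b).

For the other two corollaries, take $\rho=1$, so that $\mu\le22\lambda$. The norm $\|v_1+v_2(\cdot+r\alpha)\|_1$ equals $4e\lambda|\cos\pi(\theta_1-\theta_2)|$ in Corollary \ref{cor_2}, and $4e\lambda|\cos\pi r\alpha|$ in Corollary \ref{cor_3}. Proposition \ref{prop_band} with $\varepsilon=\varepsilon_0(1)$ therefore applies if $C_0$ is a large absolute constant. Since $\|H(x)-UP\|\le\mu$, the spectrum of $H(x)$ meets $I_U$. Theorem \ref{main} gives (a) and (b) in $I_U$, and $I_U$ does not meet $\sigma(H_0)$.

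In all three cases, $f(H_0)=0$ for the functions $f$ in (c). Write $f(E)=\int\hat f(t)e^{itE}\,dt$. By Duhamel's formula,
$$
f(H)=iU\int_\R\hat f(t)\int_0^te^{i\tau H_0}Pe^{i(t-\tau)H}\,d\tau\,dt .
$$
The commutator $[H_0,X_2-X_1]$ is bounded, so $\|(X_2-X_1)e^{i\tau H_0}P\|\le r+C|\tau|$. Since $\hat f$ decays rapidly, (c) follows.
\end{proof}

\section{Proof of Theorem \ref{weak}}

Let $h=\Delta+V$ and $\Psi_0=\delta_{(0,0)}$. The identities \eqref{ward} hold for any bounded $V$. After conjugation by $(-1)^{n_2}$, the operator $H-U$ becomes $K=L-U\Pi$. Put
$$
m_U(T)=\|(1+iTK)^{-1}\Psi_0\|^2 .
$$
This is a positive non-increasing function of $T>0$.

\begin{lemma}\label{lemma_mass}
For all $U$ outside a countable set, $m_U(T)\to0$ as $T\to+\infty$. For almost every $U$, $m_U(T)=O(T^{-1/2}\ln^2T)$.
\end{lemma}

\begin{proof}
The first claim holds whenever $\ker K=\{0\}$. If $L\Psi=U\Pi\Psi$ and $\Psi\ne0$, then $\Pi\Psi\ne0$, since $L\iota$ is injective on $\ell^2(\Z)$ by \eqref{ward}. If also $L\Psi'=U'\Pi\Psi'$, then $(U-U')\la\Pi\Psi',\Pi\Psi\ra=0$. By separability, the kernel is nontrivial for at most countably many $U$.

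For the second claim, we use spectral averaging in $U$; compare \cite{CH}. Let $\xi=\Pi\xi$. For $\im w\ge0$, put $u=(L-w\Pi-i/T)^{-1}\xi$. Then
$$
\im\la\xi,u\ra=\im w\,\|\Pi u\|^2+T^{-1}\|u\|^2 .
$$
Thus $w\mapsto\la\xi,u\ra$ is a Herglotz function, continuous up to the real axis and bounded by $\|\xi\|^2/\im w$. Its measure has mass at most $\|\xi\|^2$, which gives
\begin{equation}\label{averaging}
\int_\R\|(1+iTK)^{-1}\xi\|^2\,dU\le\frac\pi T\|\xi\|^2 .
\end{equation}

Let $N=\lceil T^{1/2}\rceil$ and $f=N^{-1}\one_{[0,N-1]}$. Then $\delta_0-f=\nabla^*y$, where $y(n)=(n+1)/N-1$ for $0\le n<N$, and $y(n)=0$ otherwise. Put $\xi=\frac12\Gamma y$, so that $\xi=\Pi\xi$ and $\|\xi\|^2\le N$. By \eqref{ward}, $PL\xi=\iota\nabla^*y$, and therefore
$$
\Psi_0=\iota f+K\xi-\Pi L\xi+U\xi .
$$
Apply $(1+iTK)^{-1}$. The first two terms give vectors of norms at most $N^{-1/2}$ and $N^{1/2}/T$. The vectors $\Pi L\xi$ and $\xi$ do not depend on $U$, so \eqref{averaging} applies to the last two terms. For each $U_0>0$ and $T\ge1$, we obtain
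$$
\int_{-U_0}^{U_0}m_U(T)\,dU\le C\bigl(N^{-1}+N/T\bigr)\le CT^{-1/2}.
$$
Hence $\sum_{j\ge1}j^{-2}2^{j/2}m_U(2^j)<\infty$ for almost every $U$. The claim follows by monotonicity in $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
The operator $K$ is bounded on $\ell^1(\Z^2)$. For $\Psi\in\ell^1(\Z^2)$, the matrices $[h,\Psi]$ and $\Pi\Psi$ have zero trace. Consequently, $\Psi_t=e^{-itK}\Psi_0$ satisfies the conservation law
$$
\sum_{n\in\Z}\Psi_t(n,n)=1,\qquad t\in\R .
$$
Split this sum at $|n|=N$, and integrate against $T^{-1}e^{-t/T}\,dt$ over $t>0$. The average of $\Psi_t$ is $(1+iTK)^{-1}\Psi_0$. By the Cauchy--Schwarz inequality,
$$
1\le\bigl((2N+1)\,m_U(T)\bigr)^{1/2}+C_p\bigl(N^{1-p}\mathcal M_p(T)\bigr)^{1/2}.
$$
If $m_U(T)\le1/12$, take $N=\lfloor1/(12m_U(T))\rfloor$. The first term is then at most $\frac12$, so $\mathcal M_p(T)\ge c_p\,m_U(T)^{1-p}$. Both claims now follow from Lemma \ref{lemma_mass}.
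\end{proof}

\end{document}
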